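\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\rank}{\mathsf{rank}}
\newcommand{\obj}{\mathsf{obj}}
\newcommand{\cl}{\mathsf{cl}}
\newcommand{\Pol}{\mathcal{P}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\eps}{\epsilon}
\renewcommand{\Pr}{\mathbf{Pr}}

\title{Polynomial smoothed complexity of fully perturbed\\ local Max-CSP of every arity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that local search has polynomial smoothed complexity for fully perturbed Maximum
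Constraint Satisfaction Problems of every fixed arity. With $n$ variables over a domain of size
$q$, constraints of arity $r$, and weights of density at most $\phi$, the longest improving
sequence that changes at most $k$ variables per step has expected length
$\phi(nq)^{O(r(r+k))}$. In particular, every pivoting rule for local Max-3SAT is polynomial when
all clause weights are perturbed. The reason is that thin level sets of the objective have only
small connected components, which we deduce from a Pl\"unnecke inequality for spaces of
polynomials. For local Max-Cut with only the existing edges perturbed, we also prove a polynomial
bound for every pivoting rule on all graphs of maximum degree up to $n^{1/\log\log n}$.
\end{abstract}

\section{Introduction}

Repeatedly making a small change that improves the current solution is about the simplest way
to attack an optimization problem. It usually stops quickly, although carefully chosen weights
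can keep it running for exponentially many steps \cite{JPY,SY}. Smoothed analysis \cite{ST} asks
whether such examples survive a small amount of noise.

We study this question for the Maximum Constraint Satisfaction Problem (Max-CSP). A Boolean
instance consists of constraints $f_1,\ldots,f_m:\{0,1\}^n\to\{0,1\}$ with weights
$X_1,\ldots,X_m\in[-1,1]$, and its objective is
\[
\obj(x)=\sum_{i\in[m]}X_if_i(x).
\]
The \emph{$k$-FLIP} algorithm changes at most $k$ variables at a time, strictly increasing $\obj$,
until this is no longer possible; FLIP is the case $k=1$. In the smoothed model an adversary
chooses the constraints and, for each weight, a distribution on $[-1,1]$ with density at most
$\phi$. The weights are then drawn independently. We write $T_k$ for the length of the longest
execution of $k$-FLIP, so both the starting point and the pivoting rule may depend on the weights.

Most of what is known concerns constraints on two variables, and Max-Cut above all. For FLIP on
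an arbitrary graph, Etscheid and R\"oglin \cite{ER} proved the bound $\phi n^{O(\log n)}$, and Chen,
Guo, Vlatakis-Gkaragkounis, Yannakakis and Zhang \cite{CGVYZ} lowered it to
$\phi n^{O(\sqrt{\log n})}$. Polynomial bounds hold for logarithmic maximum degree \cite{ET,GGM}
and for arboricity $\log^{1-\Omega(1)}n$ \cite{Sch}. In the \emph{full perturbation} model, where
every possible constraint receives noise, Angel, Bubeck, Peres and Wei \cite{ABPW} proved a
polynomial bound for Max-Cut. This was sharpened and extended to Max-3-Cut in \cite{BCC}, and
extended to network coordination games with a constant number of strategies in \cite{BKM}.
For 2-FLIP under full perturbation, \cite{CGVY} gives $\phi n^{O(\log^{10}n)}$, under a mild
condition on the pivoting rule. Without full perturbation, Michel and Scott \cite{MS} showed that
3-FLIP for Max-Cut can take $2^{\Omega(\sqrt n)}$ steps.

The paper \cite{CGVYZ} ends with three questions. What happens for Max-3SAT and other
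constraints of higher arity? What happens for larger domains? And is the true smoothed
complexity of local Max-CSP polynomial? We answer all three in the full perturbation model.
For arity three or more, we know of no published subexponential bound in this model, even for
$k=1$.

\subsection{Our results}

The \emph{degree} of a function on $\{0,1\}^n$ is the degree of its multilinear polynomial over
$\R$. We need only the following weak form of full perturbation.

\begin{definition}\label{def:complete}
An instance is \emph{complete of degree $p$} if every $f_i$ has degree at most $p$, and every
polynomial of degree at most $p$ is a linear combination of the $f_i$ plus a polynomial of degree
at most $p-1$.
\end{definition}

For example, a Max-3SAT instance with at least one clause on every triple of variables is complete
of degree three. Constants hidden in $O(\cdot)$ are absolute throughout.

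\begin{theorem}\label{thm:main}
Let $2\le p\le n$ and $1\le k\le n$. For every complete instance of degree $p$ with $n$ variables,
$m$ constraints, and independent weights of density at most $\phi$,
\[
\E[T_k]\le \phi\cdot\big(m\,n^{p+k}\big)^{O(p)} .
\]
\end{theorem}

Theorem \ref{thm:main} follows from a statement about the objective alone. Call a nonempty set
$P\subseteq\{0,1\}^n$ \emph{$k$-connected} if any two of its points are joined by a path in $P$
whose steps have Hamming length at most $k$.

\begin{theorem}\label{thm:level}
In the setting of Theorem \ref{thm:main}, let $\eps>0$. With probability at least
$1-\phi\eps\,(mn^{p+k})^{O(p)}$, every $k$-connected set on which $\obj$ varies by at most $\eps$
has at most $(n+1)^{2p-2}$ points.
\end{theorem}

\begin{corollary}\label{cor:apps}
Let $2\le r\le n$.
\begin{enumerate}
\item For Max-$r$SAT and Max-$r$XOR with distinct constraints, at least one on every set of $r$
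variables, $\E[T_k]\le\phi n^{O(r(r+k))}$.
\item The same bound holds for Max-Cut in the complete $r$-uniform hypergraph on $n\ge 2r-1$ nodes.
\item Suppose the variables $z_1,\ldots,z_n$ range over $[q]$, $q\ge2$, and there is one constraint
$z_S=a$ for every $r$-set $S$ and every $a\in[q]^S$. Then $\E[T_k]\le\phi(nq)^{O(r(r+k))}$.
\end{enumerate}
\end{corollary}

These bounds cover all improving sequences, so they remain true when some assignments are
forbidden. Part 2 thus applies to the SWAP heuristic for graph and hypergraph bisection.
Part 3 shows that better-response dynamics in fully perturbed coordination games with $r$-wise
interactions is polynomial in the numbers of both players and strategies, for each fixed $r$.

For fixed $r$, the linear dependence of the exponent on $k$ is optimal. In Max-$r$SAT with all
clauses present, $\obj$ is almost surely injective. Sorting a Hamming ball of radius
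$\lfloor k/2\rfloor$ by value then gives $T_k\ge\binom n{\lfloor k/2\rfloor}-1$.

By \cite{MS}, completeness cannot simply be dropped from Theorem \ref{thm:main}. For single flips
and constraints on two variables it may be unnecessary. We do not settle that question, but we
extend the polynomial range from logarithmic to almost polynomial degree.

\begin{theorem}\label{thm:sparse}
Consider a Boolean instance with $m$ constraints, each on at most two variables, in which every
variable shares constraints with at most $\Delta\ge2$ others. Then
\[
\E[T_1]\le \phi\,m\,n^{O(1)}\Delta^{O(\log\log n)}.
\]
In particular, FLIP for Max-Cut has polynomial smoothed complexity under every pivoting rule on
graphs of maximum degree at most $n^{1/\log\log n}$.
\end{theorem}

A polynomial bound for degree $n^{\delta}$, for any fixed $\delta>0$, would imply one for all graphs,
by adding isolated nodes.

\subsection{The rank-based approach}

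We recall the method of \cite{ER} in a form suited to higher degree. Let $P$ be the set of
assignments visited during a stretch of moves in which $\obj$ barely changes. There are too many
settings of the variables that stay fixed on $P$ for a union bound. These variables influence only
the terms of degree below $p$ in the remaining ones, so we work modulo such terms.

Let $h_j(P)$ be the dimension of the space of functions on $P$ given by polynomials of degree at
most $j$. If $\obj$ is nearly constant on $P$, then the weights nearly satisfy
\[
\rank(P):=h_p(P)-h_{p-1}(P)
\]
independent linear equations that do not depend on the fixed variables. For FLIP on a complete
graph this is the rank of the arcs used in \cite{ER,CGVYZ}.

Each equation contributes a factor of about $\phi\eps$ to the probability, and each move contributes
a factor $n^{O(k)}$ to the union bound. One therefore looks for a part of the sequence whose rank is
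proportional to its length. The polylogarithmic exponents in \cite{ER,CGVYZ,CGVY} are the
factors lost in this search.

\subsection{A new rank lemma and a cheaper union bound}

We compare the rank with a dimension instead of a length. Our Main Lemma says:
\begin{quote}
\emph{Every $k$-connected set with more than $(n+1)^{2p-2}$ points has a $k$-connected subset $P$
with $\rank(P)\ge\Omega(h_{p-1}(P)/p)$.}
\end{quote}
Call such a subset rich. Since $h_{p-1}$ is at most $(n+1)^{p-1}$, at some scale it is far from
additive over two halves of a connected set. A linear version of Pl\"unnecke's inequality
\cite{Pet,Lec} turns this overlap into growth from degree $p-1$ to degree $p$. This step was
suggested by Kneser's theorem for products of linear codes \cite{MZ}, which gives such growth
when $p=2$.

A rich set may be much larger than its rank, so we cannot afford to list it. We list only $h_p(P)$
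of its points, together with their values under a rounded objective. From the points listed so far,
a decoder interpolates the objective wherever it can, and explores the resulting connected part of
the level set. The next point is specified as a neighbor of an explored point. We choose $P$ with
$h_p(P)$ minimum, so the explored part contains no rich set, and a second use of the Main Lemma shows
that it has polynomial size. For fixed $p$ and $k$, each listed point then costs $O(\log(mn))$ bits,
however far it lies from the earlier ones.

Theorem \ref{thm:sparse} uses a different idea, which is explained in Section \ref{sec:sparse}.

\medskip\noindent\textbf{Organization.} Section \ref{sec:prelim} collects elementary facts.
Section \ref{sec:main} derives Theorems \ref{thm:main} and \ref{thm:level} from the Main Lemma, which
is proved in Section \ref{sec:lemma}. Section \ref{sec:apps} proves Corollary \ref{cor:apps}, and
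Section \ref{sec:sparse} proves Theorem \ref{thm:sparse}. Open problems are in Section \ref{sec:concl}.

\section{Preliminaries}\label{sec:prelim}

We write $[n]=\{1,\ldots,n\}$ and $[a,b)=\{a,\ldots,b-1\}$. Note that $\phi\ge1/2$. Both of our
running time bounds use the following standard conversion.

\begin{lemma}\label{lem:tail}
Suppose that for every $\eps>0$, the probability that some sequence of $L$ improving $k$-FLIP moves
has total gain at most $\eps$ is at most $\Gamma\eps$. Then $\E[T_k]\le L\,(1+2m(n+1)\Gamma)$.
\end{lemma}
\begin{proof}
The objective lies in $[-m,m]$. If $T_k\ge jL$, then some $L$ consecutive moves gain at most $2m/j$.
Hence $\Pr[T_k\ge jL]\le 2m\Gamma/j$. Since $T_k<2^n$, it suffices to sum over $1\le j\le2^n$.
\end{proof}

Until the end of Section \ref{sec:lemma}, fix $p\ge2$ and $k\ge1$, and let $N=(n+1)^{p-1}$.
For $P\subseteq\{0,1\}^n$, let $\Pol_j(P)\subseteq\R^P$ consist of the restrictions to $P$ of
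polynomials of degree at most $j$. Thus $h_j(P)=\dim\Pol_j(P)$, with $h_j(\emptyset)=0$, and
$h_{p-1}(P)\le N$. The \emph{closure} $\cl(S)$ of $S\subseteq\{0,1\}^n$ is the set of
$y\in\{0,1\}^n$ such that every polynomial of degree at most $p$ that vanishes on $S$ also vanishes
at $y$.

\begin{fact}\label{fact}
\begin{enumerate}
\item[(a)] If $Q\subseteq P$, then $h_j(Q)\le h_j(P)$ and $\rank(Q)\le\rank(P)$.
\item[(b)] The values of a polynomial of degree at most $p$ on $S$ determine its values on $\cl(S)$.
In particular $h_p(\cl(S))=h_p(S)$, and a coordinate that is constant on $S$ is constant on
$\cl(S)$. If $y\notin\cl(S)$, then $h_p(S\cup\{y\})=h_p(S)+1$.
\item[(c)] For fixed $y$, the map $x\mapsto x\oplus y$ preserves distances, degrees and closures.
\end{enumerate}
\end{fact}
\begin{proof}
For (a), restriction maps $\Pol_j(P)$ onto $\Pol_j(Q)$, and hence maps $\Pol_p(P)/\Pol_{p-1}(P)$
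onto $\Pol_p(Q)/\Pol_{p-1}(Q)$. Part (b) is immediate from the definition. The map in (c) replaces
some variables $x_i$ by $1-x_i$.
\end{proof}

\section{Main Lemma and the Proof of Theorem \ref{thm:main}}\label{sec:main}

A set $P$ is \emph{rich} if it is $k$-connected and $\rank(P)\ge h_{p-1}(P)/(200p)$.

\begin{lemma}[Main Lemma]\label{lem:main}
Every $k$-connected set with more than $N^2$ points contains a rich set.
\end{lemma}

We prove it in Section \ref{sec:lemma}. Here we use it to build a small family of certificates.
The next lemma involves no randomness.

\begin{lemma}\label{lem:cert}
Let $D$ be a positive integer and $M=(D+1)N^2(2n+2)^k$. There are families
$\calC_1,\calC_2,\ldots$, depending only on $n,p,k,D$, with the following properties.
\begin{enumerate}
\item $\calC_t$ consists of at most $M^t$ pairs $(S,\ell)$, where $S\subseteq\{0,1\}^n$,
$\ell\in\R^S$, and
\[
|S|=h_p(S)=t,\qquad \rank(S)\ge t/(201p).
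\]
\item Let $F$ be an integer-valued function on $\{0,1\}^n$ of degree at most $p$. If $F$ varies by
at most $D$ on some $k$-connected set of more than $N^2$ points, then
$F|_S-\ell\in\Pol_{p-1}(S)$ for some $t$ and some $(S,\ell)\in\calC_t$.
\end{enumerate}
\end{lemma}

\begin{proof}
We construct a pair for each $F$ as in part 2, and let $\calC_t$ be the set of all resulting pairs
with $|S|=t$.

\medskip\noindent\textbf{Choosing the points.}
Choose an integer $a$ such that the set
\[
\calB=\{y\in\{0,1\}^n:\ a\le F(y)\le a+D\}
\]
contains a $k$-connected set of more than $N^2$ points. By Lemma \ref{lem:main}, $\calB$ contains a
rich set. Choose a rich $P\subseteq\calB$ for which $t:=h_p(P)$ is minimum.

We pick $y_1,\ldots,y_t\in P$ so that $S_i=\{y_1,\ldots,y_i\}$ satisfies $h_p(S_i)=i$.
The point $y_1$ is arbitrary. Given $S_i$ with $i<t$, let $K_i$ be the $k$-connected component of
$y_1$ in $\cl(S_i)\cap\calB$. By Fact \ref{fact}, $h_p(K_i)\le i<t$. The minimality of $t$ shows
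that $K_i$ contains no rich set, so Lemma \ref{lem:main} gives
\begin{equation}\label{eq:small}
|K_i|\le N^2 .
\end{equation}
Also $P\not\subseteq K_i$, because $h_p(P)=t$. As $P$ is $k$-connected and contains $y_1$, there is a
point $y_{i+1}\in P\setminus K_i$ within distance $k$ of $K_i$. This point lies in $\calB$, so it
would belong to $K_i$ if it were in $\cl(S_i)$. Hence $y_{i+1}\notin\cl(S_i)$, and
$h_p(S_{i+1})=i+1$.

At the end $h_p(S_t)=h_p(P)$ and $h_{p-1}(S_t)\le h_{p-1}(P)$. Since $P$ is rich,
$t=h_{p-1}(P)+\rank(P)\le201p\cdot\rank(P)$. Therefore
\[
\rank(S_t)\ge\rank(P)\ge t/(201p).
\]

\noindent\textbf{Removing the fixed coordinates.}
Let $J$ be the set of coordinates that are not constant on $S_t$. By Fact \ref{fact}(b), each new
point makes at most $k$ further coordinates nonconstant, so $|J|\le kt$. Let $\hat y_i$ be $y_i$
with all coordinates outside $J$ set to zero, and put
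\[
S=\{\hat y_1,\ldots,\hat y_t\},\qquad \ell(\hat y_i)=\ell_i:=F(y_i)-a\in\{0,\ldots,D\}.
\]
Then $h_j(S)=h_j(S_t)$ for all $j$. The difference $F(y_i)-F(\hat y_i)$ comes from the monomials
of $F$ that contain a variable outside $J$. Those variables have the same values in all $y_i$.
After substituting these values, the monomials have degree at most $p-1$ in the variables of $J$.
Thus $F|_S-\ell\in\Pol_{p-1}(S)$.

\medskip\noindent\textbf{Counting the pairs.}
Let $u_i=y_i\oplus y_1$, so that $u_1=0$. The key point is that the list
$(u_1,\ell_1,\ldots,u_i,\ell_i)$ determines the set $K_i\oplus y_1$, without any further knowledge
of $F$, $a$ or $y_1$. Indeed, $u\mapsto F(u\oplus y_1)-a$ has degree at most $p$ and takes the
value $\ell_j$ at $u_j$. It is therefore determined on $\cl(\{u_1,\ldots,u_i\})$. By Fact
\ref{fact}(c), $K_i\oplus y_1$ is the component of $0$ in the part of this closure where the
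value lies between $0$ and $D$.

By \eqref{eq:small}, a given list has at most $N^2(n+1)^k(D+1)$ possible continuations
$(u_{i+1},\ell_{i+1})$. The full list determines $J$. Together with the at most $kt$ bits of
$y_1$ on $J$, it determines $(S,\ell)$. Hence $|\calC_t|\le M^t$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:level} and \ref{thm:main}, assuming Lemma \ref{lem:main}]
Let $W_i=\lfloor X_i/\eps\rfloor$ and $F=\sum_iW_if_i$. The $W_i$ are independent, and each takes any
given value with probability at most $\phi\eps$. The function $F$ is integer-valued, has degree at
most $p$, and satisfies $0\le\obj-\eps F\le\eps m$. So on a set where $\obj$ varies by at most
$\eps$, $F$ varies by at most $D:=m+1$. Apply Lemma \ref{lem:cert} with this $D$.

Fix $(S,\ell)\in\calC_t$. Since $h_p(S)=|S|$, we have $\Pol_p(S)=\R^S$. The quotient
$\R^S/\Pol_{p-1}(S)$ therefore has dimension $\rank(S)$, and by completeness it is spanned by the
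images of the $f_i$. Choose $\rank(S)$ constraints whose images form a basis, and condition on the
weights of all others. The event $F|_S-\ell\in\Pol_{p-1}(S)$ prescribes the value of $W_i$ for every
chosen constraint. Its probability is thus at most $(\phi\eps)^{\rank(S)}$.

Let $\beta=\phi\eps M^{201p}$, and suppose $\beta\le1/2$. Grouping the values of $t$ according to
$j=\lceil t/(201p)\rceil$, we see that the conclusion of Theorem \ref{thm:level} fails with
probability at most
\[
\sum_{t\ge1}M^t(\phi\eps)^{\lceil t/(201p)\rceil}\le\sum_{j\ge1}2\beta^j\le4\beta .
\]
The bound $4\beta$ is trivially valid when $\beta>1/2$. As $M=(mn^{p+k})^{O(1)}$, this proves
Theorem \ref{thm:level}.

A sequence of $N^2$ improving moves visits a $k$-connected set of $N^2+1$ distinct points, on which
$\obj$ varies by exactly the total gain. So Lemma \ref{lem:tail} applies with $L=N^2$ and
$\Gamma=4\phi M^{201p}$, and Theorem \ref{thm:main} follows.
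\end{proof}

\section{Proof of the Main Lemma}\label{sec:lemma}

In this section we abbreviate $h=h_{p-1}$. A set $B$ is \emph{independent} if $h(B)=|B|$, that is,
if every function on $B$ is given by a polynomial of degree at most $p-1$. Equivalently, evaluations
at the points of $B$ are linearly independent functionals on these polynomials. Subsets of
independent sets are independent, and every $P$ contains an independent set of size $h(P)$.

We first record two tools. We then show that a set containing two independent sets with a large
union has large rank. Finally we find such a set inside any large connected set.

\subsection{Basic lemmas}

\begin{lemma}\label{lem:interp}
If $B_1,B_2$ are independent and $Q\subseteq B_1\cup B_2$, then $\Pol_{2p-1}(Q)=\R^Q$.
\end{lemma}
\begin{proof}
Fix $x\in Q$. For $i=1,2$ we find a polynomial $g_i$ that vanishes on $B_i\setminus\{x\}$ but not
at $x$. If $B_i\cup\{x\}$ is independent, degree $p-1$ suffices.

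Otherwise $x\notin B_i$, and there are numbers $c_y$ such that $g(x)=\sum_{y\in B_i}c_yg(y)$ for all
$g$ of degree at most $p-1$. Taking $g=1$ shows that some $c_y$ is nonzero. Let $g$ have degree at
most $p-1$ and agree on $B_i$ with the indicator of this $y$. Then $g(x)=c_y\ne0$. Choose a
coordinate $j$ with $x_j\ne y_j$, and put $g_i(z)=(z_j-y_j)g(z)$. This has degree at most $p$.

Since $x$ lies in $B_1$ or $B_2$, the first case occurs at least once. So $g_1g_2$ has degree at most
$2p-1$, and on $Q$ it is a nonzero multiple of the indicator of $x$.
\end{proof}

For subspaces $U,V\subseteq\R^Q$, let $UV$ be the span of the pointwise products $uv$ with $u\in U$
and $v\in V$. The following is a linear form of Pl\"unnecke's inequality. The argument is that of
Petridis \cite{Pet}, which Lecouvey \cite{Lec} carried over to algebras. We give it in Appendix
\ref{app} to keep the paper self-contained.

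\begin{lemma}\label{lem:plun}
Let $Q$ be a finite set, and let $U\ne0$ and $V\ni1$ be subspaces of $\R^Q$ with
$\dim(UV)\le\kappa\dim U$. Then there is a nonzero subspace $U'\subseteq U$ such that
$\dim(U'V^j)\le\kappa^j\dim U'$ for all $j\ge1$.
\end{lemma}

\subsection{Two independent sets force large rank}

\begin{lemma}\label{lem:growth}
If a nonempty set $P$ contains independent sets $B_1,B_2$ with $|B_1\cup B_2|\ge1.2\,h(P)$, then
$\rank(P)\ge h(P)/(200p)$.
\end{lemma}
\begin{proof}
Choose $Q\subseteq B_1\cup B_2$ to maximize $|Q|-1.1\,h(Q)$. The maximum is at least $0.1\,h(P)$.
It is also at most $0.9\,h(Q)$, because $|Q|\le|Q\cap B_1|+|Q\cap B_2|\le2h(Q)$. Hence
\begin{equation}\label{eq:Q}
h(Q)\ge h(P)/9 .
\end{equation}
Apply Lemma \ref{lem:plun} to $U=\Pol_{p-1}(Q)$ and $V=\Pol_1(Q)$. Here $UV=\Pol_p(Q)$, so we may
take $\kappa=h_p(Q)/h(Q)$. Let $U'$ be the resulting subspace, and let $R$ be the set of points of
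$Q$ at which some function in $U'$ is nonzero.

By Lemma \ref{lem:interp}, $V^{2p-1}=\R^Q$. So $U'V^{2p-1}$ is the space of all functions supported
on $R$, and
\[
|R|\le\kappa^{2p-1}\dim U'.
\]
On the other hand, $U'$ lies in the kernel of the restriction from $Q$ to $Q\setminus R$, so
$h(Q\setminus R)\le h(Q)-\dim U'$. Comparing $Q$ with $Q\setminus R$ in the maximization gives
\[
|R|\ge1.1\,\big(h(Q)-h(Q\setminus R)\big)\ge1.1\dim U'.
\]
Thus $\kappa^{2p-1}\ge1.1$, and $\kappa-1\ge\ln\kappa\ge1/(21p)$. By Fact \ref{fact}(a) and
\eqref{eq:Q},
\[
\rank(P)\ge\rank(Q)=(\kappa-1)\,h(Q)\ge\frac{h(P)}{189p}.\qedhere
\]
\end{proof}

\subsection{Finding a rich set}

\begin{proof}[Proof of Lemma \ref{lem:main}]
Let $K$ be a $k$-connected set with no rich subset. Fix a spanning tree of $K$ whose edges have
Hamming length at most $k$. For a subtree $T$, identified with its set of points, put
$a(T)=h(T)-1$. We show by induction that
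\begin{equation}\label{eq:sqrt}
a(T)\ge\sqrt e\quad\text{whenever $T$ has $e$ edges.}
\end{equation}
Applied to the whole tree, this gives $|K|\le(N-1)^2+1\le N^2$, as required.

For $e\le1$ we have $a(T)=e$, because $p\ge2$ and affine functions separate points. Let $e\ge2$.
The tree $T$ splits into two subtrees $T_1,T_2$ that share exactly one point and have at least $e/3$
edges each. To see this, take a centroid of $T$. Every branch at the centroid has at most
$\lfloor(e+1)/2\rfloor\le2e/3$ edges. If some branch has at least $e/3$ edges, let it be $T_1$.
Otherwise collect branches until their total first reaches $e/3$.

Write $a_i=a(T_i)\ge1$, and choose independent sets $B_i\subseteq T_i$ of size $a_i+1$. Then
$|B_1\cup B_2|\ge a_1+a_2+1$. As $T$ is not rich, Lemma \ref{lem:growth} gives
$a_1+a_2+1<1.2\,(a(T)+1)$. Using $a_1+a_2\ge2$ and then the induction hypothesis,
\[
a(T)>\frac{a_1+a_2-0.2}{1.2}\ge\frac34(a_1+a_2)
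\ge\frac34\left(\sqrt{\tfrac13}+\sqrt{\tfrac23}\right)\sqrt e>\sqrt e .
\]
This proves \eqref{eq:sqrt}.
\end{proof}

\section{Max-SAT, hypergraph cuts and larger domains}\label{sec:apps}

\begin{proof}[Proof of Corollary \ref{cor:apps}]
In each case we exhibit a complete instance and apply Theorem \ref{thm:main}.

(1) A clause or parity constraint on an $r$-set $S$ is a nonzero multiple of $\prod_{i\in S}x_i$ plus
terms of lower degree. So the instance is complete of degree $r$, and $m\le(2n)^r$.

(2) The indicator that the hyperedge $S$ is cut is $1-\prod_{i\in S}x_i-\prod_{i\in S}(1-x_i)$.
For even $r$ its leading term is $-2\prod_{i\in S}x_i$, and the instance is complete of degree $r$.
For odd $r$ it has degree $r-1\ge2$, and its leading part is minus the sum of the monomials of the
$(r-1)$-subsets of $S$. By Gottlieb's theorem \cite{Got}, the inclusion matrix between the
$(r-1)$-subsets and the $r$-subsets of $[n]$ has rank $\binom n{r-1}$ over $\R$ when $n\ge2r-1$.
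So the instance is complete of degree $r-1$.

(3) Encode $z$ by the $nq$ Boolean variables $x_{i,c}=\mathbf 1\{z_i=c\}$. The constraints become
distinct monomials of degree $r$. Every other multilinear monomial of degree $r$ contains two
variables with the same index $i$, so it vanishes on all encodings. Add these monomials as
constraints, with independent weights uniform on $[-1,1]$. The new instance is complete of degree
$r$ and has at most $(nq)^r$ constraints. An improving change of $k$ variables of $z$ is an
improving flip of at most $2k$ Boolean variables.
\end{proof}

\section{Max-Cut and binary Max-CSP of almost polynomial degree}\label{sec:sparse}

We now prove Theorem \ref{thm:sparse}. Write
\[
\obj(x)=b_0+\sum_vb_vx_v+\sum_{uv\in G}J_{uv}x_ux_v,
\]
where the graph $G$ consists of the pairs $uv$ such that $x_ux_v$ has a nonzero coefficient in some
constraint. These coefficients are integers, and each constraint contributes to at most one pair.
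So the $J_{uv}$ are independent and have density at most $\phi$. The maximum degree of $G$ is at
most $\Delta$.

Let $d\ge1$ be least such that $L:=2^{2^d}\ge4n$. Then $L\le16n^2$ and $d=O(\log\log n)$. Consider
$L$ single flips at times $0,\ldots,L-1$, and let $x^t$ be the assignment just before time $t$.
As in \cite{ER,CGVYZ}, an \emph{arc} of $v$ is a pair $s<t$ of consecutive times at which $v$ is
flipped. The gains of these two moves add up to
\begin{equation}\label{eq:arc}
\pm\sum_{u:\,uv\in G}J_{uv}\,(x^t_u-x^s_u).
\end{equation}

Different arcs of a variable may give the same linear form, and a rank bound counts such arcs only
once. We will count each of them, provided that they lie in disjoint members of a fixed laminar
family of time intervals. (A family is \emph{laminar} if any two members are nested or disjoint.)

\subsection{Selecting arcs}

A \emph{dyadic interval} is one of the form $[a2^j,(a+1)2^j)$. We use $2d+1$ families of
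subintervals of $[0,L)$. The first consists of the dyadic intervals. For each
$w\in\{2,4,\ldots,2^d\}$, the family $\calL_w^-$ consists of the intervals
\[
\big[\,a2^{(b+1)w},\ a2^{(b+1)w}+c2^{bw}\,\big)\qquad(0\le b<2^d/w,\ \ 1\le c\le2^w),
\]
together with all singletons, and $\calL_w^+$ is its mirror image. Each family contains $[0,L)$ and
is laminar. Indeed, members with the same $b$ are nested or disjoint. A member with parameter $b$
lies in one dyadic interval of length $2^{(b+1)w}$, and members with a larger parameter are unions of
such intervals.

\begin{lemma}\label{lem:select}
For every sequence of $L$ flips, one of these families $\calL$ has the following property. There are
at least $L/(56d)$ arcs, each contained in a member of $\calL$ called its \emph{home}, such that arcs
of the same variable have disjoint homes.
\end{lemma}
\begin{proof}
It suffices to find the homes, since an interval with two flips of $v$ contains an arc of $v$.
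Fix a variable $v$ with $m_v\ge2$ flips, and call a dyadic interval \emph{heavy} if it contains at
least two of them. The heavy intervals form a rooted tree. Let $c_v$ be its number of leaves. The
leaves are disjoint, and each contains exactly two flips of $v$. If $\sum_vc_v\ge L/(56d)$, we take
the leaves as homes. Assume from now on that the sum is smaller.

If exactly one half of a heavy interval is heavy, call the other half a \emph{twig}. Twigs are
disjoint, each contains at most one flip of $v$, and together they contain $m_v-2c_v$ flips. The
tree nodes with one child form fewer than $2c_v$ maximal chains. A chain, together with the child of
its lowest node, is a sequence $I_{j_0}\subset\cdots\subset I_{j_1}$ with $|I_j|=2^j$. Its twigs are
$I_{j+1}\setminus I_j$ for $j\in[j_0,j_1)$.

Let $H\subseteq[j_0,j_1)$ be the set of $j$ whose twig lies to the left of $I_j$ and contains a flip
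of $v$. For each two consecutive elements of $H$, take the smallest dyadic interval of indices
$[bw,(b+1)w)$ that contains both, and call it a \emph{block}. Its midpoint separates the two
elements, so these blocks are distinct. For each of the $d$ possible widths $w$, at most two blocks
fail to lie inside $[j_0,j_1)$. At least $|H|-1-2d$ blocks remain.

For each remaining block, the part of $I_{(b+1)w}$ to the left of $I_{bw}$ is a member of
$\calL_w^-$. It is the union of the left twigs with indices in the block, so it contains at least two
flips of $v$. Treat right twigs symmetrically, and do this for all chains. The intervals obtained for
$v$ in any one family use disjoint sets of twigs, and so are disjoint.

In total $v$ receives at least $m_v-2c_v-4c_v(2d+1)\ge m_v-14dc_v$ intervals. Summing over $v$ gives
at least $L-n-L/4\ge L/2$. One of the $2d$ families $\calL_w^\pm$ receives at least $L/(4d)$ of them.
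\end{proof}

\subsection{A weighted union bound}

A \emph{symbol} is either a blank, or a variable $v$ followed by a list of at most $\Delta$
\emph{entries} $(u,\pm1)$, where each $u$ is a neighbor of $v$ in $G$. Give a nonblank symbol with
$i$ entries the mass $(4n)^{-1}(4\Delta)^{-i}$. These masses sum to at most $1/2$, and we give the
rest to the blank. For a string $\omega$ of symbols, let $\mu(\omega)$ be the product of their masses.

Fix $\eps>0$, one of the families $\calL$, and a set $A$ of variables. A \emph{test} is a tuple
$(v,s,t,I)$ with $v\in A$, home $I\in\calL$, and $s<t$ in $I$. Given a string $\omega$, let $g_u$ be
the sum of the signs of all entries for $u$ at positions $s+1,\ldots,t$. The test \emph{passes} on
$\omega$ if $g_u\ne0$ for some neighbor $u\notin A$ of $v$, and
\[
\Big|\sum_{u:\,uv\in G}J_{uv}\,g_u\Big|\le\eps .
\]
A set of tests is \emph{admissible} if tests of the same variable have disjoint homes. For
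$\lambda>0$ and $I\in\calL$, define
\[
Z(I)=\sum_{\omega}\sum_{Q}\mu(\omega)\,\lambda^{|Q|}.
\]
Here $\omega$ ranges over the strings indexed by $I$, and $Q$ ranges over the admissible sets of tests
that have homes inside $I$ and all pass on $\omega$. The terms with $Q=\emptyset$ show that
$Z(I)\ge1$.

To bound $Z$, we compare it with the same sum after some variables have been removed. This device
comes from the cavity method of statistical physics \cite{MPV}.

\begin{lemma}\label{lem:cavity}
$\Pr\big[Z([0,L))\ge3\big]\le4nL^3\lambda\phi\eps$.
\end{lemma}
\begin{proof}
For $v\in A$, let $Y_v$ be the vector of the $J_{uv}$ with $u\notin A$. Condition on all $J_{uv}$ that
belong to none of these vectors. The $Y_v$ are independent. For fixed $\omega$, a test of $v$ depends
only on $Y_v$, and it passes with probability at most $\delta:=2\phi\eps$ because the $g_u$ are
integers.

Let $I\in\calL$ have more than one element. Its maximal proper subsets in $\calL$ partition it. Let
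$Z^\circ(I)$ be the product of their $Z$-values. This is exactly the part of the sum $Z(I)$ in which no
test has home $I$.

Split $Z(I)$ according to the set $R$ of tests with home $I$; these tests have distinct variables.
Let $Z_R$ be the part of $Z^\circ(I)$ in which no test uses a variable of $R$, so that
$1\le Z_R\le Z^\circ(I)$. Let $\pi_R$ be the fraction of $Z_R$ that comes from strings on which all
tests of $R$ pass. By admissibility,
\[
Z(I)=\sum_R\lambda^{|R|}Z_R\,\pi_R\le Z^\circ(I)\sum_R\lambda^{|R|}\pi_R .
\]
No term of $Z_R$ depends on $Y_v$ for a variable $v$ of $R$. Averaging over these vectors first gives
$\E[\pi_R]\le\delta^{|R|}$. At most $nL^2$ tests have home $I$, so Jensen's inequality yields
\[
\E\ln\frac{Z(I)}{Z^\circ(I)}\le\ln\,(1+\lambda\delta)^{nL^2}\le nL^2\lambda\delta .
\]
Singletons have $Z=1$, and $\calL$ has at most $2L$ members. Summing over $I$, the logarithms
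telescope to $\E\ln Z([0,L))\le2nL^3\lambda\delta$. Since $\ln Z\ge0$ and $\ln3>1$, Markov's
inequality finishes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm:sparse}}

Identify the variables with distinct nonzero vectors in $\mathbb F_2^\rho$, where $2^\rho\le2n$, and
let $A_a=\{v:\langle a,v\rangle=1\}$. For distinct $u,v$, exactly a quarter of the vectors $a$
satisfy $v\in A_a$ and $u\notin A_a$. Put $\lambda=48n^2(8\Delta)^{224d}$.

Suppose that some $L$ improving flips have total gain at most $\eps$. Take $\calL$ and the arcs given
by Lemma \ref{lem:select}. For each arc $(s,t)$ of a variable $v$, the quantity \eqref{eq:arc} lies
in $(0,\eps]$, so $x_u^t\ne x_u^s$ for some neighbor $u$ of $v$. Fix one such $u$ for each arc. For some
$A=A_a$, at least a quarter of the arcs have $v\in A$ and $u\notin A$. Together with their homes,
these arcs form an admissible set $Q$ of tests with $|Q|\ge L/(224d)$.

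Call the $2|Q|$ endpoints of these arcs \emph{marked} times. We define a string $\omega$ that is blank
at all other times. At a marked time $t$, write the variable $v$ flipped at $t$. For each neighbor
$u$ of $v$, let $t'$ be the last marked time before $t$ at which a neighbor of $u$ is flipped, or
$t'=0$ if there is none. If $x_u^t\ne x_u^{t'}$, add the entry $(u,\,x_u^t-x_u^{t'})$.

For a test $(v,s,t,I)\in Q$ and a neighbor $u$ of $v$, the entries for $u$ telescope to
$g_u=x_u^t-x_u^s$. So all tests of $Q$ pass on $\omega$. The entries for a fixed $u$ correspond to
disjoint time intervals $[t',t)$, each containing a flip of $u$. Hence $\omega$ has at most $L$
entries, and
\[
Z([0,L))\ge\mu(\omega)\lambda^{|Q|}\ge2^{-L}(4n)^{-2|Q|}(4\Delta)^{-L}\lambda^{|Q|}\ge3^{|Q|}\ge3 .
\]
There are at most $2n(2d+1)$ pairs $(\calL,A)$. By Lemma \ref{lem:cavity}, such a sequence of flips
exists with probability at most
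\[
8(2d+1)\,n^2L^3\lambda\phi\eps=\phi\eps\cdot n^{O(1)}\Delta^{O(\log\log n)}.
\]
Lemma \ref{lem:tail} now gives Theorem \ref{thm:sparse}. \qed

\section{Conclusions}\label{sec:concl}

Under full perturbation, local search for Max-CSP takes polynomially many steps for every fixed arity
and every fixed move size, whatever the domain size and the pivoting rule. We made no attempt to
optimize the constants in the exponents, and for FLIP on complete graphs the bound of \cite{BCC} is
much better than ours.

The main remaining question is whether FLIP for Max-Cut is polynomial under every pivoting rule on
every graph. Theorems \ref{thm:main} and \ref{thm:sparse} leave open the incomplete graphs of degree
above $n^{O(1/\log\log n)}$. Theorem \ref{thm:level} is false for general graphs, since isolated nodes
can be flipped at no cost. A proof would thus have to use the fact that moves are improving, as
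Section \ref{sec:sparse} does.

Max-$q$-Cut on a complete graph with $q\ge4$ is also not covered. It has one random weight per edge,
whereas Corollary \ref{cor:apps}(3) perturbs each pair of values separately. Finally, can the exponent
$O(r(r+k))$ in Corollary \ref{cor:apps} be reduced to $O(r+k)$?

\appendix
\section{Proof of Lemma \ref{lem:plun}}\label{app}

Among the nonzero subspaces of $U$, choose $U'$ to minimize $\dim(U'V)/\dim U'$. The ratio takes
finitely many values; call its minimum $\kappa'\le\kappa$. Then $\dim(YV)\ge\kappa'\dim Y$ for every
subspace $Y\subseteq U'$.

Let $c_1,c_2,\ldots\in\R^Q$ be nowhere zero, and let $C_i$ be the span of $c_1,\ldots,c_i$. We show by
induction on $i$ that
\begin{equation}\label{eq:pet}
\dim(U'VC_i)\le\kappa'\dim(U'C_i).
\end{equation}
This is trivial for $C_0=0$. For $i\ge1$, let $Y=\{u\in U':c_iu\in U'C_{i-1}\}$. Multiplication by
$c_i$ is injective, so
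\[
\dim(U'C_i)-\dim(U'C_{i-1})=\dim U'-\dim Y .
\]
The space $c_iYV$ lies in both $c_iU'V$ and $U'VC_{i-1}$. Therefore
\[
\dim(U'VC_i)-\dim(U'VC_{i-1})\le\dim(U'V)-\dim(YV)\le\kappa'(\dim U'-\dim Y),
\]
which proves \eqref{eq:pet}.

Let $V^0$ be the space of constant functions. Each $V^{j-1}$ contains the constants, so it is spanned
by nowhere zero functions: take $1$, and add a large constant to each member of a basis. Hence
\eqref{eq:pet} gives $\dim(U'V^j)\le\kappa\dim(U'V^{j-1})$ for all $j\ge1$, and the lemma follows.
\qed

\end{document}
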